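# Spectrum of the asymmetric simple exclusion process on a periodic lattice – eigenvalues near the origin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the generator of the asymmetric simple exclusion process (ASEP) on a ring of $L$ sites, with hopping rates $1$ and $q<1$, at any density. We prove that the logarithm of the number of eigenvalues with real part above $-a$ is equivalent to an explicit multiple of $(aL^{3/2})^{2/5}$ in the whole range $L^{-3/2}\ll a\ll L$. The edge of the spectrum has a singularity with exponent $5/3$ and explicit amplitude. We also prove the asymptotic formula for the spectral gap predicted by Gwa and Spohn and by Kim. No hypothesis on the location of the Bethe roots is used.

## 1. Introduction

The relaxation of a Markov process is governed by the eigenvalues of its generator close to $0$. Without detailed balance these eigenvalues are complex, and the usual variational methods do not determine them. ASEP on a ring is a standard example, and a basic model of the Kardar–Parisi–Zhang (KPZ) universality class.

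Bethe ansatz predicts a gap of order $L^{-3/2}$, both for the totally asymmetric process (TASEP) [1, 2, 3] and for partial asymmetry [4]. Prolhac studied the bulk of the TASEP spectrum in [5]. At half-filling, he found that the entropy of eigenvalues vanishes at the origin with an exponent $2/5$, and that the edge is singular with an exponent $5/3$. The first excited states were later described for TASEP [6] and, by numerical extrapolation, for ASEP [7]. The spikes of the edge were studied in [8]. The Bethe ansatz calculations in these works rest on assumptions about which solutions of the Bethe equations contribute.

Rigorous results include the relaxation-scale fluctuations of periodic TASEP [9, 10] and its mixing time [11]. The latter bounds the TASEP gap below by a multiple of $L^{-3/2}$. Convergence of periodic ASEP to the periodic KPZ fixed point was obtained in [12] by a method that avoids Bethe roots. Generic completeness of the Bethe ansatz is known [13, 14], but it does not locate the roots. To our knowledge, neither the exponent $2/5$ nor the asymptotics of the ASEP gap had been proved.

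We prove here the two singular laws of [5] and extend them to every asymmetry, every density and every scale between the gap and the bulk. We also establish the formula for the gap. For $q>0$ the Bethe equations do not decouple, and roots may form strings. We show by a maximum principle that all eigenstates with $\operatorname{Re}E=o(L)$ have the same limiting distribution of roots, and then follow them continuously to $q=0$. Two established tools are used: the quantum Wronskian [15, 16], and contour formulas of the type found in the method of nonlinear integral equations [17, 18]. Logarithmic potentials and Wronskian sums also appear in a recent study of strings in the XXZ chain [19].

Section 2 states the results. Section 3 sets up the functional equations, whose thermodynamic limit is taken in section 4. Section 5 derives parametric formulas for the eigenvalues. They are applied to the first eigenvalues, the density and the edge in sections 6, 7 and 8. Technical steps are proved in the appendices.

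## 2. Asymmetric exclusion process on a ring

### 2.1. Markov matrix

There are $N$ particles on $L$ sites. A particle hops to an empty neighbouring site at rate $1$ to the right and at rate $q$ to the left. We set
$$\rho=N/L,\qquad \chi=\rho(1-\rho),\qquad \sigma=(1-q)\sqrt\chi .$$
Throughout, $L\to\infty$, $\rho$ has a limit in $(0,1)$, and $0\le q\le q_0$ for an arbitrary fixed $q_0<1$.

Let $M$ be the generator, acting on functions of the configuration $\eta$. Its eigenvalues $E$ are counted with algebraic multiplicity, and we call $\mathcal D=-\operatorname{Re}E$ the *rate*. The eigenvalue $0$ is simple. The rows and columns of $M$ sum to zero, so an eigenvector $f$ of unit $\ell^2$ norm satisfies
$$\mathcal D=\tfrac12\sum_{\eta\ne\eta'}M(\eta,\eta')\,|f(\eta')-f(\eta)|^2 .\tag{1}$$

### 2.2. Density and edge close to the origin

For $p,u\ge0$ put
$$s_p(u)=\operatorname{Im}\sqrt{p^2+2iu},\qquad e_p=\tfrac23s_p^3+p^2s_p .\tag{2}$$
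Define $\kappa>0$, $\theta$ and $\xi$ by
$$\int_0^\infty\!\frac{s_1\,du}{1+e^{\kappa e_1}}=\frac16,\qquad \theta=\frac2\pi\int_0^\infty\!\frac{e_1\,du}{1+e^{\kappa e_1}}-\frac1{15\pi},\qquad \xi=5\kappa\Big(\frac\theta2\Big)^{3/5}.\tag{3}$$
This $\xi$ is the constant evaluated in [5] as $1.58600$.

**Theorem 1.** *Let $\mathcal N(a)$ be the number of eigenvalues with $\mathcal D\le a$. If $L^{-3/2}\ll a\ll L$, then*
$$\log\mathcal N(a)\sim\xi\left(\frac{a\,L^{3/2}}{2(1-q)\sqrt{\rho(1-\rho)}}\right)^{2/5}.\tag{4}$$

By a diagonal argument, the upper and lower limits of $L^{-1}\log\mathcal N(eL)$ are both equivalent to $\xi(e/2\sigma)^{2/5}$ as $e\to0^+$.

**Theorem 2.** *Every sequence of eigenvalues with $\mathcal D=o(L)$ satisfies*
$$-\frac{\operatorname{Re}E}L\ge(1-o(1))\,\frac{3^{7/6}\pi^{2/3}}{10\,\sigma^{2/3}}\,\Big|\frac{\operatorname{Im}E}L\Big|^{5/3}.\tag{5}$$
*For integers $m$ with $1\le|m|\ll L$, there are eigenvalues with $\operatorname{Im}E\sim-2\pi m(1-q)\chi$ for which the two sides are equivalent.*

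The laws found in [5] correspond to $q=0$, $\rho=1/2$ and eigenvalues proportional to $L$.

### 2.3. First eigenvalues and gap

A *label* $\mathcal A$ is a pair $\mathcal A^\pm$ of finite subsets of $\mathbb Z+\frac12$. Its charges are $\Delta^\pm=\sum_{\alpha\in\mathcal A^\pm}\operatorname{sgn}\alpha$, and it is *neutral* if both vanish. Neutral labels are equivalent to pairs of integer partitions. For $\operatorname{Re}\nu>0$ let
$$w^\pm_\alpha=\pm i\sqrt{2(\nu\mp2\pi i\alpha)},\qquad \Phi_{\mathcal A}(\nu)=\frac{\operatorname{Li}_{5/2}(-e^\nu)}{\sqrt{2\pi}}-\frac13\sum_\pm\sum_{\alpha\in\mathcal A^\pm}\operatorname{sgn}(\alpha)\,(w^\pm_\alpha)^3 .\tag{6}$$
The first term is continued analytically in $\nu$ from the positive axis. Up to normalization, these are the functions introduced in [6], where uniqueness of their critical point was conjectured.

**Theorem 3.** *For every non-empty neutral label, $\Phi'_{\mathcal A}$ has exactly one zero $\nu_{\mathcal A}$ with $\operatorname{Re}\nu_{\mathcal A}>0$. The numbers $\operatorname{Re}\Phi_{\mathcal A}(\nu_{\mathcal A})$ can be ordered as $0<\mathcal E_1\le\mathcal E_2\le\dots$. For each fixed $j$, the $j$-th smallest non-zero rate is equivalent to $\sigma\mathcal E_jL^{-3/2}$. The gap corresponds to*
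$$\mathcal E_1=\max_{\nu>0}\Big[\frac{\operatorname{Li}_{5/2}(-e^\nu)}{\sqrt{2\pi}}+\frac23\operatorname{Im}(2\nu+2\pi i)^{3/2}\Big].\tag{7}$$

The numerical value given in [2, 3] is $\mathcal E_1=2\times6.509\ldots$

## 3. Functional equations for the eigenvalues

### 3.1. Transfer matrices

Let $\lambda=(y-1)/(y-q)$, and add an auxiliary site $0$. The matrix $\mathsf R_{0i}(y)$ acts on functions of $(\eta_0,\eta_i)$ as follows. The states $00$ and $11$ are fixed. The state $01$ is kept with weight $\lambda$ and exchanged with weight $1-\lambda$. The state $10$ is kept with weight $q\lambda$ and exchanged with weight $1-q\lambda$.

The stochastic six-vertex transfer matrices $T_+(y)=\operatorname{tr}_0\mathsf R_{0L}\cdots\mathsf R_{01}$ commute with each other. The operator $T_+(1)$ is a translation, and
$$M=(1-q)\,T_+(1)^{-1}T_+'(1).\tag{8}$$
Let $T_-(y)$ be the image of $T_+(1/y)$ under reflection combined with particle–hole exchange. This symmetry preserves $M$, and it will often let us treat only one of the two signs. Put
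$$G(y)=\frac{(1-y)^L}{y^N},\qquad d_+=\frac{G(y)}{G(y/q)}=q^{L-N}\lambda^L,\qquad d_-=\frac{G(y)}{G(qy)} .\tag{9}$$
Reversing the auxiliary line and exchanging its two states gives $T_-(y)=d_-(y)T_+(qy)$ for $q>0$. Hence all the $T_\pm(y)$ commute, also at $q=0$ by continuity.

On constant functions $T_+=1+d_+$, since this is the trace of a product of $2\times2$ matrices with unit row sums. The column sums are the same, because $T_+$ commutes with $M$. Moreover $T_+(\infty)=1+q^{L-N}$ on the whole space.

An *eigenstate* will mean a joint eigenvalue of this commuting family, again written $T_\pm(y)$. Each one has a common eigenvector. The joint spectrum is continuous in $q$, so it splits into $\binom LN$ continuous branches over $[0,q_0]$.

We use three known facts.

1. For fixed $k$ and large $L$, the operator $I_k=\partial_y^{k-1}(T_+^{-1}T_+')|_{y=1}$ is a sum of translates of an $L$-independent operator on $k+1$ consecutive sites [20].
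2. For $0<q<1$, generic twist and generic inhomogeneities, the algebraic Bethe vectors form a basis of each $N$-particle sector [13, section 4].
3. At $q=0$, let $y_1,\dots,y_N$ be distinct non-zero numbers with $G(y_j)=(-1)^{N-1}/\prod_ky_k$. They give a common eigenvector with $T_+=\prod_j(1-y_j/y)$ [21]. This vector is non-zero, since its component on consecutive sites is a Vandermonde determinant up to non-zero factors.

### 3.2. Quantum Wronskian

Write $Q_j=Q(q^j/y)$ and $P_j=P(q^jy)$. For each eigenstate there are polynomials $Q$ and $P$, of degrees at most $N$ and $L-N$, such that $Q(0)=P(0)=1$ and
$$T_+Q_1=Q_0+d_+Q_2,\qquad T_-P_1=P_0+d_-P_2 .\tag{10}$$
Indeed, for $q>0$, fact 2 gives Baxter's equation at generic parameters. Normalizing its solution and passing to the limit gives $Q\not\equiv0$. If $Q$ vanishes to order $k$ at $0$, then $(1-q^k)(1-q^{L-N+k})=0$, so $k=0$. The polynomial $P$ is obtained by symmetry. The coefficients of $Q$ and $P$ follow recursively and continuously from (10), which covers $q=0$.

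The relation between $T_+$ and $T_-$, together with (10), shows that the rational function $(Q_0P_0-Q_1P_1)/G$ is invariant under $y\to qy$. It is therefore a constant:
$$Q_0P_0-Q_1P_1=B\,G .\tag{11}$$
If $B=0$, the extreme powers of $y$ force $Q=P=1$, and $E=0$. From now on we exclude this stationary state.

Put $R_+=Q_0/Q_1$, $R_-=P_0/P_1$ and $Y_0=BG/(Q_1P_1)$, so that $R_+R_-=1+Y_0$. Then $T_+T_-=1+Y$ with
$$Y=Y_0+\frac{d_+R_-(y)}{R_+(y/q)}+\frac{d_-R_+(y)}{R_-(qy)}+\frac{d_+d_-}{R_+(y/q)R_-(qy)} .\tag{12}$$
For $q>0$ let $[j,k]=Q_jP_{1-k}-Q_kP_{1-j}$. One has $[j,j+1]=BG(y/q^j)$, $T_+=[0,2]/[1,2]$ and $T_-=[-1,1]/[-1,0]$. The Plücker identity gives
$$Y=\frac{[0,1]\,[-1,2]}{[-1,0]\,[1,2]} .\tag{13}$$
Thus $Y$ vanishes to order $L$ at $y=1$. The same holds at $q=0$, where $Y=BG$.

### 3.3. Function $V$

Let $y_c=-\rho/(1-\rho)$, $\ell=-\rho\log\rho-(1-\rho)\log(1-\rho)$ and
$$V=L^{-1}\log|G|,\qquad v=\rho+\frac y{1-y},\qquad\text{so that}\quad \frac{\partial V}{\partial\log|y|}=-\operatorname{Re}v .\tag{14}$$
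The set $\operatorname{Re}v=0$ is the circle $\mathcal C$ with diameter $[y_c,1]$. Along each ray from $0$, $V$ decreases strictly up to $\mathcal C$ and then increases strictly. At fixed $|y|$ it increases with $|\arg y|$. Hence $V<V(y_c)=\ell$ on $\mathcal C\setminus\{y_c\}$.

For $t\ge\ell$, the set $\{V>t\}$ has an inner component $\Omega_-(t)\ni0$ and an outer component $\Omega_+(t)\ni\infty$. We write $\Omega_\pm=\Omega_\pm(\ell)$ and $D=\{V<\ell\}$. The open set
$$\mathcal B=\{y\in D:\ V(y)<V(qy),\ V(y)<V(y/q)\}$$
contains $\mathcal C\setminus\{y_c\}$.

## 4. Thermodynamic limit

We call a sequence of non-stationary eigenstates *slow* if $\mathcal D=o(L)$. We allow $q$ to depend on $L$ and pass freely to subsequences. In limiting objects, $q$ and $\rho$ denote their limits. Estimates proved along every slow sequence hold uniformly over any family with $\sup\mathcal D=o(L)$. The letters $c,C$ denote positive constants.

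We use standard properties of functions $L^{-1}\log|f_L|$, with $f_L$ holomorphic, that are locally uniformly bounded above [22]. Unless they tend to $-\infty$, a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function. The distributions of zeros then converge, and continuous upper bounds on the limit hold on compact sets up to $o(1)$. If the limit is $0$, Cartan's lemma gives $|f_L|=e^{o(L)}$ on compact sets, outside discs of total radius $o(1)$.

We prove in this section that, for every slow sequence,
$$L^{-1}\log|B|\to-\ell,\qquad L^{-1}\log|Q_0|\to(V-\ell)\mathbf 1_{\Omega_-},\qquad L^{-1}\log|P_0|\to(V-\ell)\mathbf 1_{\Omega_+}.\tag{15}$$

### 4.1. Transfer matrix near the real axis

Near $y=1$ one has $|T_\pm|\le C^L$. By (13) and the Schwarz lemma, $|Y|\le(C|y-1|)^L$. Hence $T_\pm$ have no zero in a fixed disc around $1$.

The rows and columns of $I_k$ sum to zero for $k<L$. Each off-diagonal transition of $I_k$ is a product of a bounded number of neighbouring exchanges. The Cauchy–Schwarz inequality and (1) then give $\|I_kf\|^2\le C_kL\mathcal D=o(L^2)$. All Taylor coefficients at $1$ of the normal family $L^{-1}\log(T_+/T_+(1))$ therefore tend to $0$. So $\tau=\lim L^{-1}\log|T_+|$ vanishes near $1$.

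Appendix A shows that every eigenstate satisfies
$$|T_+(y)\,T_+(\bar y)|\le4\tag{16}$$
in a connected complex neighbourhood of $(1,\infty)$ that does not depend on $L$. There, the subharmonic function $\tau(y)+\tau(\bar y)$ is non-positive, and it vanishes near $1$. By the maximum principle it vanishes identically. Both terms are then harmonic, and **$\tau=0$ in a neighbourhood of the whole half-line $(1,\infty)$.**

### 4.2. Distribution of the Bethe roots

Appendix A also shows that
$$|Q(u)|,\ |P(u)|\le L^Ce^{CL|u|}.\tag{17}$$
Hence $L^{-1}\log|Q_0|$ and $L^{-1}\log|P_0|$ have subsequential limits $U_+$ and $U_-$, with $U_+(\infty)=U_-(0)=0$. The leading coefficient of $P$ is $\pm B/(1-q^{L-N})$, so $\ell_*=-\lim L^{-1}\log|B|$ belongs to $(-\infty,\infty]$. Put $W(y)=U_+(y/q)+U_-(qy)$. Equation (11) gives
$$U_++U_-\le\max(W,\,V-\ell_*).$$

Suppose first that $\ell_*<\infty$, and let $\Sigma$ be the open set where $W<V-\ell_*$. On its compact subsets $1/Y_0$ is exponentially small. So $Q_0P_0$ has no zero there, $U_\pm$ are harmonic, and $U_++U_-=V-\ell_*$.

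*Large $y$.* The function $U_--(1-\rho)\log|y|$ extends subharmonically to $\infty$. Its value $k$ there is at least $-\ell_*$, by Cauchy's inequality. The last display gives $k\le\max(k+(1-\rho)\log q_0,-\ell_*)$, so $k=-\ell_*$. Thus $\Sigma$ contains all large $y$, and $U_+$ is harmonic at $\infty$.

For large $y$, $d_+$ is exponentially small, and (10) gives $\tau(y)=U_+(y)-U_+(y/q)$. By section 4.1 and unique continuation, this difference vanishes near $\infty$. Hence $U_+=0$ near $\infty$.

*Continuation inwards.* Let $t\ge\max(\ell,\ell_*)$ be minimal with $\Omega_+(t)\subset\Sigma$. On $\Omega_+(t)$ one has $U_+=0$ and $U_-=V-\ell_*$. By the maximum principle, $U_-\le t-\ell_*$ on the complement.

If $t>\ell_*$, this inequality is strict in the interior, since $U_-(0)=0$. For $y\in\partial\Omega_+(t)$ we then have $U_+(y/q)=0$ and $U_-(qy)<V(y)-\ell_*$. So $\partial\Omega_+(t)\subset\Sigma$, which contradicts minimality unless $t=\ell$. The same argument applies to $\Omega_-$.

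If $\ell_*<\ell$, a single component of $\Sigma$ therefore contains $\Omega_+$, $y_c$ and $\Omega_-$. On it $U_+=U_-=0$, so $V$ is constant, which is absurd. Hence $\ell_*\ge\ell$ and $t=\ell_*$. Off $\Omega_+(\ell_*)$ we have $U_-\le0=U_-(0)$, so $U_-$ vanishes there. In conclusion,
$$U_\pm=(V-\ell_*)\mathbf 1_{\Omega_\mp(\ell_*)} .$$

If $\ell_*=\infty$, then $U_++U_-\le W$. The circular mean of $U_+$ is non-increasing in the radius and that of $U_-$ is non-decreasing. Both means are therefore constant, and $U_\pm=0$.

*Exclusion of $\ell_*>\ell$.* In that case, Cartan's lemma gives two circles on which $Y_0$ is exponentially small. Their radii $r_1<|y_c|<r_2$ stay away from $|y_c|$. Let $y_j$ and $\tilde y_j$ be the zeros of $Q_0$ and $P_0$. The mean of $\log|R_+R_-|$ on $|y|=r$ is
$$\sum_j\big(\log^+|y_j/r|-\log^+|qy_j/r|\big)+\sum_j\big(\log^+|r/\tilde y_j|-\log^+|qr/\tilde y_j|\big).$$
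All terms are non-negative, so every $|y_j|\le r_1+o(1)$ and every $|\tilde y_j|\ge r_2-o(1)$.

On $|y|=|y_c|$, $Y_0$ is then exponentially small by the maximum principle, and there are Laurent expansions
$$\log(1+Y_0)=\sum_{k\ne0}(1-q^{|k|})a_ky^k,\qquad \log Q_1P_1=\sum_{k\ne0}q^{|k|}a_ky^k .$$
Thus $\log Q_1P_1=O(\max|Y_0|)$, and $\log(1+Y_0)=BG+O(|B|^2e^{2L\ell})$. The left side has mean zero, while the mean of $G$ has modulus $\binom LN\ge e^{L\ell}/(L+1)$. Hence $|B|e^{L\ell}\ge c/L$, a contradiction. This proves (15).

### 4.3. Zeros of the transfer matrices

We record three consequences of (15).

(a) On compact subsets of $\Omega_\pm$, including $\infty$ or $0$, one has $T_\pm=R_\pm(1+O(e^{-cL}))\ne0$ and $R_\pm=e^{o(L)}$. To include $\infty$ and $0$, apply the maximum principle to $1/Y_0$.

(b) On compact subsets of $\mathcal B$, $Y=O(e^{-cL})$. Indeed, each term of (12) has a negative exponential rate, and $Y$ is holomorphic.

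(c) In a small fixed disc around $y_c$, (12) gives $Y=BGe^{-L\Gamma}$ with $L\Gamma=\log Q_1P_1+O(e^{-cL})=o(L)$. In this disc $L^{-1}\log|T_\pm|\to U_\pm$. The limiting distribution of the zeros of $T_\pm$ there is thus carried by $\partial\Omega_\mp$, and has no atom.

## 5. Parametric formulas for the eigenvalues

### 5.1. Contour integrals

Near $y_c$ put $x=\log(y/y_c)$ and write $G=G(y_c)e^{L\zeta_0^2/2}$. The series $\zeta_0=\sqrt\chi\,x+\dots$ has real coefficients. By (c) and the Morse lemma, there is a coordinate $\zeta$ in a fixed disc such that
$$Y=e^{\nu+L\zeta^2/2},\qquad \zeta=\zeta_0+O(\gamma),\qquad \gamma=\max|\Gamma'|=o(1).\tag{18}$$
The parameter $\nu$ is defined modulo $2\pi i$, and we choose $\nu=o(L)$. Let $\beta=\operatorname{Re}\nu$, $p=\sqrt{2\max(\beta,0)}$ and $w=\sqrt L\,\zeta$.

Deform $\mathcal C$ near $y_c$ so that it follows $\operatorname{Re}\zeta=0$, and elsewhere stays in $\mathcal B$. Since $Y$ is even in $\zeta$ and small on the rest of the contour, $\log(1+Y)$ is single-valued along it. Zeros on the contour come in pairs $\pm\zeta$. We count one member of each pair on each side, and understand the formulas as limits.

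Let $Z_+$ be the zeros of $T_+$ outside the contour, and $Z_-$ the zeros of $T_-$ inside. We call these zeros *defects*. The argument principle gives $|Z_+|=|Z_-|$. Define
$$\mathcal X(h)=\sum_{Z_+}h-\sum_{Z_-}h-\frac1{2\pi i}\oint\log(1+Y)\,dh .\tag{19}$$
The jump of the Cauchy integral and Liouville's theorem give
$$T_+(\infty)\,e^{\mathcal X(\log(y-\,\cdot\,))}=\begin{cases}T_+(y)&y\text{ outside},\\ 1/T_-(y)&y\text{ inside}.\end{cases}\tag{20}$$

Let $\phi=v+\chi x+(1-2\rho)L^{-1}\log(G/G(y_c))$. Differentiation gives $d\phi=v^2dx$, so $\phi=\sqrt\chi\,\zeta_0^3/3+\dots$. We evaluate (20) at $y=0$ and $y=1$, and its derivative at $y=1$. Using (8) and $|T_+(1)|=1$, we obtain, up to $O(e^{-cL})$,
$$\mathcal X(x)=2\pi im\ \ (m\in\mathbb Z),\qquad \mathcal X(v)=\frac E{1-q},\qquad \operatorname{Re}\mathcal X(\phi)=-\frac{\mathcal D}{1-q}.\tag{21}$$

### 5.2. Defects far from $y_c$

The zeros of $1+Y$ near $y_c$ satisfy $w^2=2(\pm2\pi i\alpha-\nu)$ with $\alpha\in\mathbb Z+\frac12$. Fix a small $r>0$. We call the zeros with $|\alpha|\le r^2L/4\pi$ *soft*. By (c), only $o(L)$ of them are defects. All other defects are *hard*, and $n$ denotes their number.

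By (a) and (b), hard defects accumulate on a compact subset of $\overline D$ disjoint from $\mathcal C$ and from the negative axis. For these we take $x=i\pi+\log(y/|y_c|)$, with the principal logarithm.

Write $\Theta(n)$ for a quantity between $c_rn$ and $C_rn$, where the positive constants may depend on $r$. We claim that, for $H=\operatorname{Re}x$ and for $H=-\operatorname{Re}\phi$,
$$\sum_{Z_+,\ \rm hard}H-\sum_{Z_-,\ \rm hard}H=\Theta(n).\tag{22}$$

Along a level line of $V$, the form $v\,dx$ is imaginary, so $-\operatorname{Re}d\phi=|v|^2\,d\log|y|$. Both choices of $H$ thus increase strictly with $|y|$ along such a line. For $t\le\ell$, each half of the line $V=t$ crosses $\mathcal C$ once, and the part with larger $|y|$ is outside.

Let $H_{\mathcal C}(t)$ be the value of $H$ at the crossing, extended continuously by $0$ for $t\ge\ell$. Then $\pm(H-H_{\mathcal C}(V))\ge c_r$ at the hard defects of $Z_\pm$. Appendix B shows that the levels $V$ in $Z_+$ and $Z_-$ match, so the signed sum of $H_{\mathcal C}(V)$ is $o(n)$. This proves (22).

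### 5.3. Expansion near $y_c$

For the soft defects $w_j$, let $\varepsilon_j=\pm1$ on $Z_\pm$ and $s_j=\varepsilon_j\operatorname{Re}w_j\ge0$. Define
$$\begin{aligned}S_k&=\sum_j\varepsilon_jw_j^k-\frac1{2\pi i}\int_{i\mathbb R}\log(1+e^{\nu+w^2/2})\,d(w^k),\\ A_k&=L^{-k/2}\Big(\sum_j|w_j|^k+(1+p)^{k+2}\Big).\end{aligned}\tag{23}$$
We have $|w_j|^2=2s_j^2+2\beta$, and there are $O(1+t^2)$ zeros with $|w|\le t$. Put $\delta=(A_3/L)^{1/5}$, which is $o(1)$. Splitting the sums at $|w|=\delta\sqrt L$, or at $s=p$, gives
$$A_k\le CL\delta^{k+2}\ \ (k\le3),\qquad A_{k+1}\le CrA_k,\qquad L^{k/2}A_k\asymp\sum_js_j^k+(1+p)^{k+2}.\tag{24}$$

Since $|Z_+|=|Z_-|$, we have $S_0=O(n)$. Hence $\mathcal X(h)=O(A_1+n)$ for $h$ bounded and holomorphic near $\overline D$ and the disc. Apply this to the derivative of (20), at the points $y/q^k$ and $q^ky$. As $Q_1P_1=\prod_{k\ge1}R_+(y/q^k)R_-(q^ky)$, property (a) gives $\gamma\le C(A_1+n)/L$. By (24), $\gamma(A_1+n)=o(A_3+n)$.

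Replacing $\zeta_0$ by $\zeta$ therefore costs only $o(A_3+n)$. For $h=\sum_{k\ge1}h_k\zeta_0^k$ and $k_1\le3$, we get
$$\mathcal X(h)=\sum_{k=1}^{k_1}h_kL^{-k/2}S_k+\sum_{\rm hard}\pm h+O(A_{k_1+1})+o(A_3+n).\tag{25}$$
The integral in $S_2$ vanishes by parity, so $\operatorname{Re}S_2=-2\beta S_0=o(Ln)$. Combining (21), (22) and (25) gives
$$\frac{\operatorname{Re}S_1}{\sqrt{\chi L}}+\Theta(n)=O(A_3),\tag{26}$$
$$\frac{\mathcal D}\sigma=-\frac{\operatorname{Re}S_3}{3L^{3/2}}+\Theta(n)+O(A_4)+o(A_3),\tag{27}$$
$$\frac{S_1}{\sqrt{\chi L}}=2\pi im+O(A_2+n),\qquad E=-\frac{\sigma S_1}{\sqrt L}+O(A_2+n).\tag{28}$$
The constants in the terms $O(A_k)$ do not depend on $r$.

From $-\varepsilon_j\operatorname{Re}w_j^3/3=\frac23s_j^3+2\beta s_j$ we obtain the exact identity
$$-\tfrac13\operatorname{Re}S_3=\tfrac23\sum_js_j^3+2\beta\operatorname{Re}S_1+\frac1{2\pi}\int_{\mathbb R}(2\beta-t^2)\log|1+e^{\nu-t^2/2}|\,dt .$$
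Replacing the logarithm by $\max(\beta-t^2/2,0)$ changes the last term by $O(1)$, and turns it into $4p^5/15\pi$. By (26) and $\beta=o(L)$, the middle term contributes $o(A_3+n)$ to (27). Therefore
$$\frac{\mathcal D}\sigma=\frac{(1+O(r))\,\mathcal W+O(1)}{L^{3/2}}+\Theta(n),\qquad \mathcal W=\frac23\sum_js_j^3+\frac{4p^5}{15\pi}.\tag{29}$$
For small $r$, equations (24), (26) and (29) imply
$$A_3+n\asymp_r\mathcal D+L^{-3/2},\qquad A_1\le\frac{C(1+p)^3}{\sqrt L},\qquad n\le\frac{C_r(1+p)^3}{\sqrt L}.\tag{30}$$

We next show that $\beta\ge c$. Otherwise $\beta\le o(1)$ along a subsequence. By (30), $n=0$ and $\sum|w_j|$ is bounded, so $m=0$ and $S_1\to0$. There are two cases.

- If there is a defect, then $\beta\ge-s_j^2/2$ is bounded. A limit of $\nu$ modulo $2\pi i$ contradicts inequality (C.1) of Appendix C.
- If there is none, Laplace's method gives $\sqrt{2\pi\chi L}\,\mathcal X(x)=\operatorname{Li}_{3/2}(-e^\nu)+o(e^\beta)$. This contradicts (21), because $\beta=o(L)$ and $|\operatorname{Li}_{3/2}(z)|\ge c|z|$ for $|z|\le1$.

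The soft zeros are thus the simple zeros $w^\pm_\alpha$ of (6). We define the label $\mathcal A$ of the eigenstate as the indices $\alpha>0$ of zeros of $T_+$, together with the indices $\alpha<0$ of zeros of $T_-$. Then
$$-S_3/3=\Phi_{\mathcal A}(\nu),\qquad S_1=\Phi'_{\mathcal A}(\nu).$$
For $|\operatorname{Im}\nu|<\pi$ this follows directly from (23). It persists for all $\operatorname{Im}\nu$: when a zero crosses the contour, the jump of the sum cancels that of the integral.

### 5.4. Continuation in $q$

Appendix C shows that, for any label, if $\beta_1,\beta_2\ge c$ and $\bar\beta=\max(\beta_1,\beta_2)$ is large enough, then
$$|\Phi'_{\mathcal A}(\nu_1)-\Phi'_{\mathcal A}(\nu_2)|\ge c\,\bar\beta^{1/2}\,|\nu_1-\nu_2| .\tag{31}$$

Consider a branch on an interval of $q$ where $\sup\mathcal D=o(L)$, and choose $\nu$ continuously. The soft zeros are simple, so each remains a zero of the same factor $T_\pm$. A change of $\operatorname{Im}\nu$ by $2\pi k$ moves about $2|k|$ of them across the contour. Each of these is a defect before or after the change, so $\operatorname{Im}\nu$ remains $o(L)$. Hard defects cannot cross the contour or the negative axis. Hence **$\mathcal A$, $n$ and $m$ are constant on the interval.**

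Let $q_1,q_2$ be two points of the interval. By (24), (28) and (30),
$$|\Phi'_{\mathcal A}(\nu_1)-\Phi'_{\mathcal A}(\nu_2)|\le Cr(1+\bar\beta)^{3/2}+C_r\beta_1^{3/2}.$$
If $\bar\beta$ is large and $r$ is small, (31) gives $|\nu_1-\nu_2|\le C_r\beta_1$. Each $w^2$ then changes by $O(\beta_1)$, and $O(\beta_1)$ zeros cross the contour. So $A_3(q_2)\le C_rA_3(q_1)$. If $\bar\beta$ is bounded, the same inequality follows from (30).

In both cases $\mathcal D(q_2)\le C_r(\mathcal D(q_1)+L^{-3/2})$. Apply this to the largest interval around $q_1$ on which $\mathcal D\le\sqrt{L(\mathcal D(q_1)+1)}$. That interval must be all of $[0,q_0]$. Thus **a branch that is slow at one value of $q$ is uniformly slow on $[0,q_0]$.**

It remains to enumerate the branches at $q=0$. Let $K$ range over the $N$-element subsets of $(\mathbb Z+\frac{N-1}2)/L\mathbb Z$, and let $K_0=\{k:|k|<N/2\}$. Appendix D proves the following for large $L$.

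- The non-stationary eigenstates at $q=0$ are in bijection with the sets $K\ne K_0$.
- For a slow state, $\nu$ can be chosen so that $\mathcal A^\pm$ consists of the soft $\alpha$ with $\pm(N/2+\alpha)\in K\triangle K_0$. The other elements of $K\triangle K_0$ are the $n$ hard defects. If $n=0$, then $m=\Delta^+=-\Delta^-$.
- If $|K\triangle K_0|=o(L)$, the state is slow.

In particular, each non-empty label with $\Delta^+=-\Delta^-=m$ and $\max|\alpha|=o(L)$ defines one slow branch with $n=0$. All its defects have $\zeta=o(1)$, so $A_{k+1}=o(A_k)$. Equations (27), (28) and (30) give, for every $q\le q_0$,
$$\Phi'_{\mathcal A}(\nu)=2\pi im\sqrt{\chi L}+o(\beta^{3/2}),\qquad \frac{L^{3/2}\mathcal D}\sigma=(1+o(1))\operatorname{Re}\Phi_{\mathcal A}(\nu)+o(1).\tag{32}$$

## 6. First eigenvalues

Appendix C proves uniqueness of $\nu_{\mathcal A}$ and identifies the smallest critical value with (7). It also shows that $\Phi'_{\mathcal A}\sim-(2\nu)^{3/2}/3\pi$ at infinity. For a fixed non-empty neutral label, (32) therefore forces $\nu$ to be bounded, and then $\nu\to\nu_{\mathcal A}$. Hence $L^{3/2}\mathcal D/\sigma\to\operatorname{Re}\Phi_{\mathcal A}(\nu_{\mathcal A})$.

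Conversely, suppose that $\mathcal D\le CL^{-3/2}$. By (28) and (30), $n=m=0$, so the label is neutral. For a neutral label, the signed number of defects among the $w^+_\alpha$ is $-\operatorname{Im}\nu/2\pi+O(1)$. Therefore
$$|\operatorname{Im}\nu|\le CA_0 .\tag{33}$$
Since $L^{3/2}A_3$ is bounded, so are $\nu$ and all the $w_j$. The label thus belongs to a finite set independent of $L$. This proves Theorem 3.

## 7. Density of eigenvalues

Put $X=aL^{3/2}/\sigma$, so that $1\ll X\ll L^{5/2}$. By (26), (29) and (30), a non-stationary eigenstate with $\mathcal D\le a$ satisfies
$$n\le C_ra,\qquad \sum_js_j=\frac{p^3}{3\pi}+o(X^{3/5}),\qquad \mathcal W\le(1+Cr)X .\tag{34}$$
The soft zeros form four sequences, according to the signs of $\operatorname{Re}w$ and $\operatorname{Im}w$. In each sequence $|\operatorname{Re}w|=s_p(u)$, where $u=|\operatorname{Im}\nu\mp2\pi\alpha|$ advances in steps of $2\pi$.

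### 7.1. Optimal distribution of defects

For $\omega>0$ and real $\mu$, let
$$\Psi(\omega,p,\mu)=\frac2\pi\int_0^\infty\log\big(1+e^{-\omega e_p-\mu s_p}\big)\,du+\frac{\omega p^5}{15\pi}+\frac{\mu p^3}{3\pi}.$$
Write $\langle h\rangle=\frac2\pi\int_0^\infty h\,(1+e^{\omega e_p+\mu s_p})^{-1}du$. From $\partial_pe_p=ps_p$ and $\partial_ps_p=-ps_p/(2s_p^2+p^2)$ we get
$$\partial_\mu\Psi=\frac{p^3}{3\pi}-\langle s_p\rangle,\qquad \frac1p\,\partial_p\Psi=\omega\,\partial_\mu\Psi+\mu\Big(\frac p\pi+\Big\langle\frac{s_p}{2s_p^2+p^2}\Big\rangle\Big).$$

For $p>0$, $\Psi$ is strictly convex in $\mu$ and has a minimizer $\mu(p)$. By scaling and (3), $\mu(p)$ has the sign of $p_*-p$, where $\omega p_*^3=\kappa$. The second identity then shows that
$$\sup_{p\ge0}\,\inf_\mu\Psi=\Psi(\omega,p_*,0)=:\Psi_*(\omega).$$
By scaling, $\Psi_*$ is a positive multiple of $\omega^{-2/3}$. By stationarity, $-\Psi_*'=\theta p_*^5$. Hence $\theta>0$ and $\Psi_*=\frac32\omega\theta p_*^5$. Choosing $\omega$ so that $\theta p_*^5=X$, we obtain
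$$\omega X+\Psi_*=\tfrac52\kappa\theta p_*^2=\xi\,(X/2)^{2/5}.\tag{35}$$

### 7.2. Upper bound

By section 5.4, an eigenstate is determined by three data: the hard part of $K\triangle K_0$, the integer nearest to $\operatorname{Im}\nu/2\pi$, and the ranks of the soft defects in the four sequences.

The hard part has at most $\sum_{n\le C_ra}\binom Ln$ possible values. The logarithm of this number is $O(a\log(L/a))=o(X^{2/5})$.

The integer has $O(X^2)$ possible values. For $X\ge\sqrt L$ this follows from $\nu=o(L)$. For $X<\sqrt L$, equations (24), (28) and (30) give $n=m=0$, and (33) applies.

To count the ranks, round $p=O(X^{1/5})$ to an integer and replace each $u$ by $2\pi$ times its rank. This changes each $s_j$ by $O(1)$. There are $O(X^{2/5})$ defects by (24), so (34) is preserved. By (34),
$$\mathcal W=\sum_je_p(u_j)-\frac{p^5}{15\pi}+o(X).$$
For any $\mu=O(X^{-1/5})$, the exponential Chebyshev inequality bounds the number of choices with given $p$ by
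$$\exp\big((1+Cr)\,\omega X+\Psi(\omega,p,\mu)+o(X^{2/5})\big).$$
The ratio $p/X^{1/5}$ lies in a compact interval, so finitely many values of $\mu X^{1/5}$ approximate $\inf_\mu\Psi$ uniformly. We sum over $p$, use (35), and let $r\to0$. This gives the upper bound in (4).

### 7.3. Lower bound

Fix $\epsilon\in(0,1)$. Choose $p$ with $\theta p^5=(1-\epsilon)X$, and $\Lambda\to\infty$ with $\Lambda p^2=o(L)$. Select each half-integer $\alpha\in(0,\Lambda p^2)$ independently, with probability $(1+e^{\kappa e_p(2\pi\alpha)/p^3})^{-1}$.

By the law of large numbers and (35), there are $\exp((\frac58\kappa\theta+o(1))p^2)$ typical subsets. For these, the sums of $s_p$, $(s_p^2+p^2)^{1/2}$ and $e_p$ are equivalent to their means. Keeping only the most frequent cardinality loses a subexponential factor.

Use four such subsets as the positive parts and the reflected negative parts of $\mathcal A^\pm$. This gives $\exp((\frac52\kappa\theta+o(1))p^2)$ neutral labels. At $\nu_0=p^2/2$ they satisfy
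$$\Phi'_{\mathcal A}(\nu_0)=o(p^3),\qquad \operatorname{Re}\Phi_{\mathcal A}(\nu_0)\sim\theta p^5 .$$
The real parts follow from (3), and the imaginary parts in $\Phi'_{\mathcal A}$ cancel between $\alpha>0$ and $\alpha<0$.

By (31) and (32), the true parameter is $\nu=\nu_0+o(p^2)$. Since $\Phi'_{\mathcal A}=O(p^3)$ between $\nu_0$ and $\nu$, we get $\mathcal D=(1-\epsilon+o(1))a$. Distinct labels give distinct branches. Letting $\epsilon\to0$ completes the proof of Theorem 1.

## 8. Edge of the spectrum

Take $a=\mathcal D$ in the definition of $X$. If $X$ is bounded, then $n=m=0$, and (28) gives $E=O(1/L)$. Inequality (5) then follows from Theorem 3.

If $X\to\infty$, equations (24) and (28) give
$$|\operatorname{Im}E|=\sigma L^{-1/2}\big(J+o(X^{3/5})\big),\qquad J=\Big|\sum_j\varepsilon_j\operatorname{Im}w_j\Big| .$$
A defect contributes $t=(s^2+p^2)^{1/2}$ to $J$ if it lies in two of the four sequences, and $-t$ if it lies in the other two. The functions
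$$t-\sqrt3\,s\qquad\text{and}\qquad \tfrac{\sqrt3}5p^2t-\tfrac23s^3-\tfrac4{15}p^2s$$
are both positive exactly for $s<p/\sqrt2$. They are non-positive when $t$ is replaced by $-t$. Their sums over the defects are therefore largest when the defects fill $s<p/\sqrt2$ in the first two sequences.

For that configuration, integration over $0<u<\sqrt3p^2/2$ gives, at leading order,
$$\sum s=\frac{p^3}{3\pi},\qquad J=\frac{2\sqrt2\,p^3}{3\pi},\qquad \mathcal W=\frac{2\sqrt6\,p^5}{15\pi}.$$
By (34), the actual eigenstate has the same $\sum s$. It follows that
$$J\le\frac{2\sqrt2\,p^3}{3\pi}+o(X^{3/5}),\qquad \mathcal W\ge\frac{\sqrt3}5p^2J-o(X).$$
Eliminating $p$ gives $\mathcal W\ge\frac1{10}3^{7/6}\pi^{2/3}J^{5/3}-o(X)$. Together with (34) and $r\to0$, this proves (5).

For the case of equality take $K=K_0+m$, as in [5]. Then $\Phi_{\mathcal A}(\nu)=\Phi_\emptyset(\nu')$ with $\nu'=\nu-2\pi im$. Equations (32) and (C.2) give
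$$-\frac{(2\nu')^{3/2}}{3\pi}\sim2\pi im\sqrt{\chi L},$$
so $|\arg\nu'|\to\pi/3$. Integrating (C.2), we find $\operatorname{Re}\Phi_{\mathcal A}\sim\sqrt3\,|2\nu'|^{5/2}/30\pi$. Substitution in (28) and (32) completes the proof of Theorem 2.

## 9. Conclusion

Close to the origin, the density of eigenvalues, the edge of the spectrum and the first relaxation rates depend on $q$ and $\rho$ only through $(1-q)\sqrt{\rho(1-\rho)}$. The exponent $2/5$ connects the KPZ scale $L^{-3/2}$ to the bulk with no intermediate regime.

We have not determined the spectrum for $q>0$ at a fixed non-zero value of $E/L$, where strings may have a positive density. Our estimates are also not uniform as $q\to1$, so they do not cover the weakly asymmetric crossover. The bound (16) uses little beyond the local structure of the transfer matrix, and may be useful for other stochastic vertex models.

## Appendix A. Bounds valid for all eigenstates

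### A.1. Proof of (16)

With two auxiliary sites $0$ and $0'$, the product $T_+(y)T_+(\bar y)$ is the partial trace of $\mathsf G_L\cdots\mathsf G_1$, where $\mathsf G_i=\mathsf R_{0i}(y)\mathsf R_{0'i}(\bar y)$. Let $u=1/y=(1-\lambda)/(1-q\lambda)$. In each sector of fixed $\eta_0+\eta_{0'}+\eta_i$, the matrix $\mathsf G_i$ preserves constant functions and the complex measure $u^{\eta_0}\bar u^{\eta_{0'}}$.

For $\operatorname{Re}u>0$, give the auxiliary space the Hilbert norm
$$\|f\|^2=|f_{00}|^2+\frac{|uf_{10}+\bar uf_{01}|^2}{2\operatorname{Re}u}+\frac{\operatorname{Re}u}2\,|f_{10}-f_{01}|^2+|u|^2|f_{11}|^2 ,$$
and give the sites the ordinary $\ell^2$ norm. The scalar product with the indicator of a sector is then integration over that sector against the preserved measure. Hence $\mathsf G_i$ is the identity on the span of these indicators, and it preserves their orthogonal complement.

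For real $y>1$, the norm is that of $\ell^2(u^{\eta_0+\eta_{0'}})$. Both factors of $\mathsf G_i$ are then self-adjoint, with eigenvalues $1$ and $(1+q)\lambda-1\in(-1,1)$. Their common fixed vectors are constant on each sector. So $\mathsf G_i$ is a strict contraction on the complement.

This strict inequality for an $8\times8$ matrix persists for nearby complex $y$, uniformly in $q\le q_0$. Thus $\|\mathsf G_L\cdots\mathsf G_1\|\le1$, and the partial trace has norm at most $4$.

### A.2. Proof of (17)

For $|u|\le1/2$, the $\ell^\infty$ norm of $\mathsf R_{0i}$ is at most $1+C|u|$. Hence $|T_+|\le2e^{CL|u|}$, while $|d_+|\le q_0^{L-N}e^{CL|u|}$. The function $T_+-1-d_+$ vanishes at $u=0$, so it is $O(\epsilon)$ on $|u|\le\epsilon/L$.

Let $\mathsf m$ be the maximum of $|Q-1|$ on this disc. Equation (10) and the Schwarz lemma give $\mathsf m\le(1+C\epsilon+o(1))q_0\mathsf m+C\epsilon$. So $\mathsf m\le1$ for small $\epsilon$.

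Equation (10) also gives
$$\max_{|u|\le t}|Q|\le3e^{CLt}\max_{|u|\le q_0t}|Q| .$$
Iterating $O(\log L)$ times proves (17) for $|u|\le1/2$. It extends to all $u$ because $\deg Q\le L$. The bound for $P$ follows by symmetry.

## Appendix B. Strings

Fix $t<t'<\ell$. We prove that, along a slow sequence and for large $L$,
$$\#\{z\in Z_-:V(z)<t\}\le\#\{z\in Z_+:V(z)<t'\}.\tag{B.1}$$
If $q\to0$, then $\mathcal B=D$ and both sides vanish.

Otherwise, for any bounded range of $j\ge0$, (15) and Cartan's lemma give $|Q_j|,|P_j|=e^{o(L)}$ near $\{V\le t'\}$, outside discs of total radius $o(1)$ in the variable $\log y$. Project these discs to the torus $\mathbb C^*/q^{\mathbb Z}$, merge those that overlap, and lift them back. We obtain disjoint discs of radius $o(1)$, forming a family invariant under $y\to qy$.

Off the discs, $R_+R_-=1+o(1)$. Also $T_+\sim R_+$ outside and near $\mathcal C$, and $T_-\sim R_-$ inside and near $\mathcal C$. So every defect with $V\le t'$ lies in a disc. Let $\mathsf n(\mathsf D)$ be the number of zeros of $Q_0$ in a disc $\mathsf D$. For discs in the region considered, the winding number of $R_+$ gives
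$$|Z_+\cap\mathsf D|-|Z_-\cap\mathsf D|=\mathsf n(\mathsf D)-\mathsf n(\mathsf D/q).\tag{B.2}$$

In a given orbit of discs, let $\mathsf D$ be the innermost one containing a point of $Z_-$ with $V<t$. Let $k\ge1$ be minimal such that $\mathsf D/q^k$ is not contained in $\{V<t'\}$. This $k$ is bounded. Telescoping the Wronskian gives
$$\frac{[0,k+1]}{[k,k+1]}=\sum_{j=0}^k\frac{G(y/q^j)}{G(y/q^k)}\,\frac{Q_0Q_{k+1}}{Q_jQ_{j+1}} .$$
The left side is holomorphic in $\mathsf D$. On $\partial\mathsf D$, the behaviour of $V$ along rays makes the last term $Q_0/Q_k$ exponentially larger than the others. Its winding number is therefore non-negative, that is, $\mathsf n(\mathsf D)\ge\mathsf n(\mathsf D/q^k)$. Summing (B.2) over $\mathsf D,\dots,\mathsf D/q^{k-1}$, and then over orbits, proves (B.1).

By symmetry, (B.1) also holds with $Z_+$ and $Z_-$ exchanged. List the values of $\min(V,\ell)$ at the hard defects of $Z_+$ and of $Z_-$ in increasing order, and pad the shorter list with $\ell$. These values are bounded below, since no defect is near $y=1$. Applying (B.1) on a fine grid of levels shows that the two lists differ termwise by $o(1)$. This is the matching used in (22).

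## Appendix C. Functions $\Phi_{\mathcal A}$

### C.1. The half-plane $\operatorname{Re}\nu\le0$

Let $d$ be the distance from $\operatorname{Im}\nu$ to $\pi+2\pi\mathbb Z$. For $\operatorname{Re}\nu\le0$,
$$\operatorname{Re}S_1=\sum_js_j-\frac1{2\pi}\int_{\mathbb R}\log|1+e^{\nu-t^2/2}|\,dt>0\tag{C.1}$$
whenever $d\le\pi/3$ or there is at least one defect.

Indeed, for $d\le\pi/3$ the logarithm is negative for $t\ne0$. For $d>\pi/3$, each defect has $s_j\ge\sqrt d>1$, while the subtracted term is at most $1/\sqrt{2\pi}$.

### C.2. Large $\nu$

For the empty label, the integral term of $S_1$ is $-(2\beta)^{3/2}/3\pi+O(1+\sqrt\beta)$. The defects give a Riemann sum for $-\pi^{-1}\int_\beta^\nu\sqrt{2z}\,dz$. Thus, uniformly in $\operatorname{Re}\nu\ge0$,
$$\Phi'_\emptyset(\nu)=-\frac{(2\nu)^{3/2}}{3\pi}+O(1+|\nu|^{1/2}).\tag{C.2}$$
The same holds for each fixed label.

For any label, $\Phi''_{\mathcal A}$ is the sum of two terms. The first, $-\sum_j\varepsilon_j/w_j$, has non-positive real part. The second is $2\pi i$-periodic and equals $\Phi''_\emptyset$ for $|\operatorname{Im}\nu|<\pi$. Cauchy's estimate applied to (C.2) gives $\operatorname{Re}\Phi''_{\mathcal A}\le C-c\sqrt\beta$ for $\beta$ bounded away from $0$. Integrating along the segment $[\nu_1,\nu_2]$ proves (31).

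### C.3. Critical points

Let $\mathcal A$ be neutral and non-empty. It has a defect for every $\nu$, so (C.1) gives $\operatorname{Re}\Phi'_{\mathcal A}>0$ on the imaginary axis. By (C.2), the argument of $\Phi'_{\mathcal A}$ runs from about $\pi/4$ to about $7\pi/4$ along a large half-circle. The total winding number is $1$, so there is a unique zero, and it is simple.

Adding a box to one of the two partitions moves the index of one zero of $T_+$ from $\alpha$ to $\alpha+1$. We interpolate by
$$\Phi_t=\Phi_{\mathcal A}-\tfrac13\big((w^\pm_{\alpha+t})^3-(w^\pm_\alpha)^3\big),\qquad 0\le t\le1 .$$
Since $\operatorname{Re}w^\pm_\alpha$ increases with $\alpha$, the inequality $\operatorname{Re}\Phi_t'>0$ persists on the imaginary axis. So $\Phi_t$ has a unique simple critical point $\nu_t$, and
$$\frac d{dt}\operatorname{Re}\Phi_t(\nu_t)=\pm2\pi\operatorname{Im}w^\pm_{\alpha+t}>0 .$$
The smallest critical value thus belongs to a single box, for instance $\mathcal A^+=\{-\frac12,\frac12\}$ and $\mathcal A^-=\emptyset$.

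For real $\nu$, the corresponding $\Phi_{\mathcal A}$ is the real function in (7). It satisfies $\Phi_{\mathcal A}(0)>0$ and $\Phi'_{\mathcal A}(0)>0$, and it tends to $-\infty$. Its unique critical point is therefore its maximum on the positive axis, and $\mathcal E_1>0$.

## Appendix D. Eigenstates of TASEP

Following [5], let $g(y)=(1-y)/y^\rho$ and $\psi=\log g^{-1}$. The function $\psi$ is holomorphic in $|z|<e^\ell$ and continuous on the closed disc. It satisfies $|\operatorname{Im}\psi|<\pi$ except at $e^{\ell\pm i\pi\rho}$. The boundary arc $|\arg z|<\pi\rho$ corresponds to $\partial\Omega_-$, and the complementary arc to $\partial\Omega_+$.

For $\operatorname{Re}b\ge-\ell$ put $B=(-1)^Ne^{Lb}$ and $\nu=L(b+\ell)$. The zeros of $1+BG$ are $y_k=g^{-1}(e^{2\pi ik/L-b})$, and $k=\pm(N/2+\alpha)$ corresponds to $w^\pm_\alpha$. The set $\{y_k\}_{k\in K}$ solves the Bethe equations if
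$$b=F_K(b),\qquad F_K(b)=\frac1L\sum_{k\in K}\psi(e^{2\pi ik/L-b}).$$

For $\operatorname{Re}\nu=0$ and $|\operatorname{Im}\nu|<\pi$, the complex form of Jensen's formula gives
$$L\,(F_{K_0}(b)-b)=-\frac1{2\pi i}\oint_{|y|=|y_c|}\log(1+BG)\,\frac{dy}y=O(L^{-1/2}).\tag{D.1}$$
No multiple of $2\pi i$ appears, because both sides are real at $\nu=0$.

*Bijection.* Let $K\ne K_0$ and $\operatorname{Re}\nu=0$. By Jensen's formula, $L\operatorname{Re}(F_K-b)$ is the sum of $|\log|z/y_c||$ over the defects $z$, minus the mean of $\log|1+BG|$ on $|y|=|y_c|$. After multiplication by $\sqrt{\chi L}$, each defect contributes at least $\sqrt d-o(1)$, and the mean converges uniformly to the integral term of (C.1).

For large $L$ we thus have $\operatorname{Re}(F_K-b)>0$, unless there is no defect and $d>\pi/3$. In that remaining case, $K=K_0+m'$ with $|\operatorname{Im}\nu-2\pi m'|<\pi$ and $m'\ne0$. Then (D.1) gives $L(F_K-b)=-2\pi im'+o(1)$.

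In all cases, $b-F_K(b)$ avoids $[0,\infty)$ on the boundary of the half-plane. Since $F_K$ is bounded, the number of solutions of $b-F_K(b)=t$ is independent of $t\ge0$. It equals $1$ for large $t$, by Rouché's theorem.

Each $K\ne K_0$ therefore gives a solution with distinct roots. The roots determine $b$ and hence $K$. By fact 3 of section 3.1, we obtain $\binom LN-1$ distinct eigenstates. With the stationary state, they exhaust the spectrum.

*Value of $m$.* For a slow state, (15) gives $b=L^{-1}\sum_K\log y_k\to-\ell$. Hence $\nu=L(b+\ell)=o(L)$ is an admissible choice, and it identifies $\mathcal A$ and the hard defects with $K\triangle K_0$.

Suppose that $n=0$, so that $\Delta^++\Delta^-=0$. At the zeros $w^\pm_\alpha$ one has $x=\log(y/|y_c|)\pm i\pi$. Equation (D.1) and analytic continuation in $\nu$ give
$$\mathcal X(x)=L(F_K-b)+i\pi(\Delta^+-\Delta^-).$$
Thus $m=\Delta^+$.

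*Slow states.* Suppose that $|K\triangle K_0|=o(L)$. Any limit of $b$ solves $b=F(b)$, where $F(b)=\int_{-\rho/2}^{\rho/2}\psi(e^{2\pi iu-b})\,du$. The bound $|\operatorname{Im}\psi|<\pi$ gives $\operatorname{Re}F'<1$, except at isolated boundary points. So $b-F(b)$ is injective on the closed half-plane, and (D.1) shows that the limit is $b=-\ell$. Finally,
$$\frac EL=\frac1L\sum_{k\in K}\frac{y_k}{1-y_k}\longrightarrow-\frac1{2\pi i}\oint_{\partial\Omega_-}\frac y{1-y}\,d\log g=0,$$
since the integrand is holomorphic in $\Omega_-$.
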